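\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Mod}{\hbox{{\rm Mod-}}}
\newcommand{\Add}{\mathrm{Add}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\res}{{\restriction}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}

\begin{document}
\title{Enochs' conjecture is equivalent to the weak Vop\v enka principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
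Enochs conjectured that covering classes of modules are closed under direct limits. Zhang recently found a counterexample assuming that there are no measurable cardinals. We prove the conjecture, for all rings and all covering classes, from the weak Vop\v enka principle alone. We also show that this hypothesis is necessary, already for modules over a free algebra of rank three. Thus Enochs' conjecture is equivalent to the large cardinal axiom ``Ord is Woodin''.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\cC$ be a class of modules. A \emph{$\cC$-precover} of a module $X$ is a homomorphism $f:C\to X$ with $C\in\cC$ through which all homomorphisms from members of $\cC$ to $X$ factor. It is a \emph{$\cC$-cover} if, in addition, all endomorphisms $g$ of $C$ with $fg=f$ are invertible. The class is \emph{precovering}, or \emph{covering}, when every module has a precover, or a cover, respectively. Preenvelopes and preenveloping classes are defined dually.

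Covers supply relative homological algebra with minimal resolutions. The standard way to obtain them is a theorem of Enochs \cite{En}: in a class closed under direct limits, precovers can be refined to covers. Flat covers, for example, arise in this way \cite{BEE}. Enochs asked whether all covering classes do.

\begin{conj}[Enochs]
Over any ring, a class of modules which is covering is also closed under direct limits.
\end{conj}

For projective modules this is part of Bass' characterization of perfect rings \cite{Ba}. Angeleri H\"ugel, \v Saroch and Trlifaj \cite{AST} proved it for the left class of a cotorsion pair whose right class is closed under direct limits; see also \cite{BPS}. \v Saroch \cite{Sa} treated the classes $\Add(M)$, assuming that there are many non-reflecting stationary sets. Bazzoni and \v Saroch \cite{BS} showed that the conjecture is consistent for all classes of modules filtered by a set. In both papers the additional set theory can be dropped when the generating modules are $\aleph_n$-presented for a fixed $n<\omega$. In the other direction, Zhang \cite{Zh} constructed a counterexample under the assumption that no measurable cardinal exists, and asked whether the conjecture is refutable in ZFC or independent of it.

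\smallskip

We determine the status of the conjecture exactly. Our main result, Theorem~\ref{t:main}, derives it in full from the weak Vop\v enka principle, with no restriction on the class and no other set-theoretic hypothesis. In the appendix we show that if the principle fails, then every precovering class closed under direct summands, over any algebra over a field, is the restriction of a covering class. So the conjecture is equivalent to the weak Vop\v enka principle and hence, by a theorem of Wilson, to the axiom ``Ord is Woodin''; see Corollary~\ref{c:equiv}.

\section{Preliminaries}

Rings are associative and unital, modules are right modules, and classes of modules are closed under isomorphisms. Since the conjecture quantifies over classes, we work in G\"odel--Bernays set theory with global choice, a conservative extension of ZFC. Our arguments use global choice only in the appendix.

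A \emph{graph} is a set with a binary relation. The \emph{weak Vop\v enka principle} (WVP) of \cite{ART} says that there is no sequence of graphs $(\Gamma_\alpha\mid\alpha\in\Ord)$ with exactly one homomorphism $\Gamma_\beta\to\Gamma_\alpha$ for $\alpha\le\beta$ and none for $\alpha>\beta$. Wilson \cite{W2} proved that WVP is equivalent to ``Ord is Woodin'', the statement that for every class $A$ there is an $A$-strong cardinal. We need two consequences of WVP.
\begin{enumerate}
\item[(W1)] There are arbitrarily large measurable cardinals \cite{ART,W2}.
\item[(W2)] Every class of modules closed under products and direct summands is preenveloping; see \cite[Corollary~I.15]{AR1} and \cite[Theorem~1.4]{W1}.
\end{enumerate}

From now until the appendix, $\cC$ is a covering class over a fixed ring, ``cover'' means $\cC$-cover, and $\cK$ is the class of all kernels of covers. Given a cover $f:C\to X$, a \emph{lift} of $g:A\to X$ is a homomorphism $h:A\to C$ with $fh=g$.

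\begin{lem}\label{l:basic}
Let $f:C\to X$ be a cover.
\begin{enumerate}
\item For all homomorphisms $y:Z\to\Ker(f)$ and $u:C\to Z$, the map $uy$ lies in the Jacobson radical of $\End(Z)$.
\item If $f':C'\to X'$ is a cover of a direct summand $X'$ of $X$, then every lift $C'\to C$ of $f'$ is a split monomorphism.
\item If $f$ is a split epimorphism, then it is an isomorphism. Consequently, $\cC$ is closed under direct sums and direct summands.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $a\in\End(Z)$ we have $f(1-yau)=f$. So $1-yau$ is invertible, and hence so is $1-auy$.

(2) Let $\varepsilon$ be the lift, $q:X\to X'$ a retraction and $\rho:C\to C'$ a lift of $qf$. Then $f'\rho\varepsilon=f'$, so $\rho\varepsilon$ is invertible.

(3) If $fs=1$, then $sf$ is invertible. The identity of a direct sum of modules from $\cC$, or of a summand of such a module, has a lift.
\end{proof}

Call a submodule $N\subseteq M$ \emph{$\cK$-pure} if every homomorphism from $N$ to a module in $\cK$ extends to $M$.

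\begin{lem}\label{l:lift}
Let $N$ be $\cK$-pure in $M\in\cC$, let $f:C\to X$ be a cover, and let $g:M\to X$. Then every lift of $g\res N$ extends to a lift of $g$. In particular, $M/N\in\cC$.
\end{lem}

\begin{proof}
Let $s$ be a lift of $g\res N$ and $t$ a lift of $g$. Extend $s-t\res N:N\to\Ker(f)$ to $M$ and add the result to $t$. Taking the projection $M\to M/N$ for $g$ and $s=0$ shows that the cover of $M/N$ splits.
\end{proof}

We also need a free set lemma. The use of an almost disjoint family in its proof follows Whitley \cite{Wh}.

\begin{lem}\label{l:free}
Let $\kappa<\chi$ be infinite regular cardinals. For each $\alpha<\chi$, let $\mathcal I_\alpha$ be an ideal of subsets of $\chi$, possibly improper, which contains all singletons. Suppose that there is no family of $\kappa$ pairwise disjoint sets outside $\mathcal I_\alpha$. Then there is $A\subseteq\chi$ of cardinality $\chi$ such that $A\in\mathcal I_\alpha$ for all $\alpha\in A$.
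\end{lem}

\begin{proof}
Since $\chi$ is regular, it has $\chi^+$ unbounded subsets with pairwise bounded intersections. Any $\kappa$ of them have pairwise disjoint tails. So, for each $\alpha$, fewer than $\kappa$ of them fail to have a tail in $\mathcal I_\alpha$. Hence one of them has a tail in every $\mathcal I_\alpha$. Thin it out to an unbounded set $A'$ such that $\{\beta\in A'\mid\beta>\alpha\}\in\mathcal I_\alpha$ for all $\alpha\in A'$.

By the assumption on $\mathcal I_\alpha$, we can recursively define $c:A'\to\kappa$ so that $\{\beta\in A'\cap\alpha\mid c(\beta)=c(\alpha)\}\in\mathcal I_\alpha$ for all $\alpha\in A'$. Let $A$ be a fibre of $c$ of cardinality $\chi$.
\end{proof}

\section{The main theorem}

We shall prove the following statement by induction on the ordinal $\lambda$.

\medskip
\noindent$(P_\lambda)$\quad\emph{If $(N_i\mid i<\lambda)$ is an increasing chain of direct summands of a module $M\in\cC$, then $\bigcup_{i<\lambda}N_i$ is $\cK$-pure in $M$.}
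\medskip

Most of the work goes into the next proposition. It is modelled on the characterization of pure-injective modules $K$ by the extension of the summation map $K^{(\lambda)}\to K$ to $K^\lambda$ \cite[Theorem~7.1]{JL}. Its proof uses tree modules and a counting argument in the tradition of \cite{ES} and \cite[Lemma~A.1]{Sa}. The prediction in two directions at the end is borrowed from Shelah's black box for $\aleph_n$-free groups \cite{Sh}.

\begin{prop}\label{p:sum}
Assume {\rm(W1)}. Let $\lambda$ be an infinite regular cardinal such that $(P_i)$ holds for all $i<\lambda$. Let $K=\prod_{j\in J}K_j$ with $K_j\in\cK$, and let $z:Z\to K$ and $\pi:M\to Z^\lambda$ be covers. For $i<\lambda$, let $\delta_i:Z\to M$ be a lift of the $i$th coordinate embedding. Then there is $e:M\to K$ such that $e\delta_i$ is a cover of $K$ for every $i<\lambda$.
\end{prop}

\begin{proof}
Write $K_j=\Ker(p_j)$, where $p_j:D_j\to L_j$ is a cover.

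\smallskip
\emph{Step 1: a chain of summands.} We regard $Z^i$ as a summand of $Z^\lambda$ and construct an increasing chain $(N_i\mid i<\lambda)$ of submodules of $M$ such that $\pi$ restricts to a cover $N_i\to Z^i$. Each $N_i$ is then a summand of $M$ by Lemma~\ref{l:basic}(2).

Put $N_0=0$. Given $N_i$, the map $(\pi\res N_i)\oplus1_Z:N_i\oplus Z\to Z^{i+1}$ is a cover. So Lemma~\ref{l:basic}(2) allows us to put $N_{i+1}=N_i\oplus\delta_i(Z)$.

Let $i$ be a limit ordinal, $N'=\bigcup_{l<i}N_l$, and $\pi':M'\to Z^i$ a cover. By recursion on $l<i$, using $(P_l)$ and Lemma~\ref{l:lift}, we find a lift $\varphi:N'\to M'$ of $\pi\res N'$. Each $\varphi\res N_l$ is a split monomorphism. By $(P_i)$, the map $\varphi$ therefore identifies $N'$ with a $\cK$-pure submodule of $M'$. Hence the inclusion $N'\subseteq M$ extends to a lift $M'\to M$ of $\pi'$. This lift is injective, and we let $N_i$ be its image.

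Put $N=\bigcup_{i<\lambda}N_i$ and fix retractions $r_i:M\to N_i$. Using $(P_i)$ at limit stages, we also obtain a homomorphism
\[\xi=(\xi_j)_{j\in J}:N\to K\quad\text{with}\quad\xi\delta_i=z\ \text{ for all }i<\lambda.\]

\emph{Step 2: boxes.} Let $\mathfrak r$ be the Jacobson radical of $\End(Z)$. A \emph{box} is a subgroup of $\Hom(Z,K)$ which is contained in $z\mathfrak r$ and has the form $H=\prod_{j\in J}H_j$ with subgroups $H_j\subseteq\Hom(Z,K_j)$. The set $\mathcal H$ of all boxes is closed under finite sums.

If $f:C\to X$ is a cover and $y:Z\to\Ker(f)$, then
\[[y]:=\Hom(C,K)y=\prod_{j\in J}\Hom(C,K_j)y\]
is a box. Indeed, every map $C\to K$ factors through $z$, so Lemma~\ref{l:basic}(1) applies.

Suppose that the proposition fails. Then for each sequence $(H^i\mid i<\lambda)$ of boxes there is $j\in J$ such that
\begin{equation}\label{e:bad}
\text{no }e_j:M\to K_j\text{ satisfies }(\xi_j-e_j)\delta_i\in H^i_j\text{ for all }i<\lambda.
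\end{equation}
For otherwise $e=(e_j)_{j\in J}$ would satisfy $e\delta_i\in z(1+\mathfrak r)$, and every $e\delta_i$ would be a cover.

\smallskip
\emph{Step 3: tree modules.} Let $\Omega$ be a set of sequences of length $\lambda$, each $\eta\in\Omega$ having a \emph{colour} $j(\eta)\in J$. Put $M_\eta=M\oplus D_{j(\eta)}\in\cC$ and define $\iota_\eta:N\to M_\eta$ by $\iota_\eta(x)=(x,\xi_{j(\eta)}(x))$. Let $X(\Omega)$ be the quotient of $\bigoplus_{\eta\in\Omega}M_\eta$ by the relations
\[\iota_\eta(x)=\iota_\zeta(x)\qquad(i<\lambda,\ x\in N_i,\ \eta\res i=\zeta\res i),\]
and let $\mu_\eta:M_\eta\to X(\Omega)$ be the canonical maps.

Call $\Omega'\subseteq\Omega$ \emph{closed} if for each $\zeta\in\Omega\setminus\Omega'$ there is a largest $i=i(\zeta)<\lambda$ such that $\zeta\res i=\eta\res i$ for some $\eta\in\Omega'$. In this case we define $q:X(\Omega)\to X(\Omega')$ as follows. On $M_\zeta$ with $\zeta\in\Omega'$ it is the canonical map. On the other $M_\zeta$ it is $(x,d)\mapsto\mu_\eta\iota_\eta r_i(x)$, with $i$ and $\eta$ as above.

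To check the relations, let $\zeta\res l=\zeta'\res l$ and $x\in N_l$. If some $\eta\in\Omega'$ extends $\zeta\res l$, then $\iota_\zeta(x)$ and $\iota_{\zeta'}(x)$ both go to $\mu_\eta\iota_\eta(x)$. Otherwise $i(\zeta)=i(\zeta')<l$, and the same formula applies to both. Thus $X(\Omega')$ is a summand of $X(\Omega)$ with retraction $q$. In particular, this holds for $X(\{\eta\})=M_\eta$.

A \emph{frame} for a cover $f:C\to X(\Omega)$ is a family of lifts $s_\eta:N\to C$ of the maps $\mu_\eta\iota_\eta$ such that $s_\eta\res N_i$ depends only on $\eta\res i$. Frames exist by recursion on $i$, using $(P_i)$ and Lemma~\ref{l:lift}.

\smallskip
\emph{Step 4: counting.} Fix a measurable cardinal $\kappa$ greater than $\lambda$, $|M|$ and all $|D_j|$. Fix a strong limit cardinal $\nu>\kappa+|J|+|\mathcal H|$ of cofinality $\lambda$. Then $\nu^{<\lambda}=\nu$ and $\nu^\lambda=2^\nu$.

\smallskip
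\noindent\textbf{Claim.} \emph{Suppose that the members of $\Omega$ have at most $\nu$ proper initial segments in total. Let $\Omega_0\subseteq\Omega$ consist of $2^\nu$ sequences of the same colour $j$, and let $s$ be a frame for a cover $f:C\to X(\Omega)$. Then there are $\eta\in\Omega_0$, $u:C\to K_j$ and a lift $h:M_\eta\to D_j$ of $(0,p_j):M\oplus D_j\to L_j$ such that $us_\eta=h\iota_\eta$.}
\smallskip

Let $\chi$ be the least cardinal with $2^\chi>2^\nu$, so that $\nu<\chi\le2^\nu$. It is regular, since otherwise $2^\chi=(2^{<\chi})^{\cf(\chi)}=2^\nu$. Shrink $\Omega_0$ to cardinality $\chi$.

For $A\subseteq\Omega_0$, let $g_A:X(\Omega)\to L_j$ be $(0,p_j)$ on each $M_\eta$ with $\eta\in A$, and zero on the other $M_\eta$. This is well defined because $p_j\xi_j=0$. For $\eta\in\Omega_0$, choose a lift $t_\eta:M_\eta\to C$ of $\mu_\eta$ and put
\[v_\eta=t_\eta\iota_\eta-s_\eta:N\to\Ker(f).\]
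Let $\mathcal I_\eta$ consist of those $A\subseteq\Omega_0$ such that, for every $B\subseteq A$, the map $g_Bf$ has a lift $h:C\to D_j$ with $hv_\eta=0$. This is an ideal, as $g_B$ is additive in $B$.

The ideal contains all singletons. Indeed, let $h_\zeta$ be the retraction $X(\Omega)\to M_\zeta$ followed by the projection onto $D_j$. Then $g_{\{\zeta\}}=p_jh_\zeta$, and the lift $h_\zeta f$ vanishes on $\Ker(f)$.

Next, let $(B_\alpha\mid\alpha<\kappa)$ be pairwise disjoint subsets of $\Omega_0$, and choose lifts $h_\alpha$ of $g_{B_\alpha}f$. Fix a nonprincipal $\kappa$-complete ultrafilter on $\kappa$. Since $|D_j|<\kappa$, for each $x\in C$ the elements $h_\alpha(x)$ have the same value $h_\infty(x)$ for almost all $\alpha$. This defines a homomorphism $h_\infty:C\to D_j$. Each element of $X(\Omega)$ is killed by all but finitely many $g_{B_\alpha}$, so $p_jh_\infty=0$. Hence $h_\alpha-h_\infty$ is a lift of $g_{B_\alpha}f$. Since $|N|<\kappa$, we have $(h_\alpha-h_\infty)v_\eta=0$ for almost all $\alpha$. It follows that there is no family of $\kappa$ pairwise disjoint sets outside $\mathcal I_\eta$.

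Lemma~\ref{l:free} now gives $A\subseteq\Omega_0$ of cardinality $\chi$ with $A\in\mathcal I_\eta$ for all $\eta\in A$. For each $B\subseteq A$ choose a lift $h_B$ of $g_Bf$. The family $(h_Bs_\zeta\mid\zeta\in\Omega)$ is determined by one map $N_i\to D_j$ for each initial segment of length $i<\lambda$. So there are at most $2^\nu<2^\chi$ such families, and two different sets $B,B'\subseteq A$ give the same one. We may assume that there is $\eta\in B\setminus B'$.

The map $(g_B-g_{B'})f$ has the lift $h''=h_B-h_{B'}$, which satisfies $h''s_\eta=0$. Since $A\in\mathcal I_\eta$, it also has a lift $h'$ with $h'v_\eta=0$. Then $u=h'-h''$ takes values in $K_j$, and $us_\eta=h's_\eta=h't_\eta\iota_\eta$. As $p_jh't_\eta=(g_B-g_{B'})\mu_\eta=(0,p_j)$, the Claim holds with $h=h't_\eta$.

\smallskip
\emph{Step 5: prediction.} Let $T={}^{<\lambda}\nu$ and $\Omega_1={}^\lambda\nu$. There are at most $2^\nu$ functions $T\to\mathcal H$. So we can assign to each $a\in\Omega_1$ a function $c_a:T\to\mathcal H$ in such a way that every function occurs $2^\nu$ times. Let $\Omega_2$ be the set of all sequences $b=(b_i\mid i<\lambda)$ of functions $b_i:\Omega_1\to\mathcal H$.

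Regard $\Omega=\Omega_1\times\Omega_2$ as a set of sequences of pairs. Colour $(a,b)\in\Omega$ by some $j$ satisfying \eqref{e:bad} for the boxes
\begin{equation}\label{e:boxes}
H^i=c_a(a\res(i+1))+b_{i+1}(a)\qquad(i<\lambda).
\end{equation}
Let $f:C\to X=X(\Omega)$ be a cover with a frame $s$.

The columns $\{a\}\times\Omega_2$ and the rows $\Omega_1\times\{b\}$ are closed. Let $X'_a$ and $X''_b$ be the corresponding summands of $X$. By Lemma~\ref{l:basic}(2), there are summands $C'_a$ and $C''_b$ of $C$ on which $f$ restricts to covers of $X'_a$ and $X''_b$. Choose frames for all these covers. For $\eta=(a,b)$ this gives two more lifts of $\mu_\eta\iota_\eta$, namely $s'_\eta:N\to C'_a$ and $s''_\eta:N\to C''_b$.

Since $\delta_i(Z)\subseteq N_{i+1}$, the map $(s_{(a,b)}-s'_{(a,b)})\delta_i$ depends only on $a$ and $b\res(i+1)$. Hence we can recursively construct $b\in\Omega_2$ such that
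\[b_{i+1}(a)=[(s_{(a,b)}-s'_{(a,b)})\delta_i]\qquad\text{for all }i<\lambda,\ a\in\Omega_1.\]
Fix this $b$. As $s$ and $s''$ are frames, there is $c:T\to\mathcal H$ such that
\[c(a\res(i+1))=[(s''_{(a,b)}-s_{(a,b)})\delta_i]\qquad\text{for all }i<\lambda,\ a\in\Omega_1.\]
There are $2^\nu$ pairs $(a,b)$ with $c_a=c$. Since $\cf(2^\nu)>|J|$, as many of them have one and the same colour $j$. Apply the Claim to these pairs, the cover $C''_b\to X''_b$ and the frame $s''$. We obtain $\eta=(a,b)$ with $c_a=c$, a map $u:C''_b\to K_j$ and a lift $h$ of $(0,p_j)$ such that $us''_\eta=h\iota_\eta$. The boxes \eqref{e:boxes} belonging to this $\eta$ satisfy
\begin{equation}\label{e:guess}
[(s''_\eta-s'_\eta)\delta_i]\subseteq H^i\qquad\text{for all }i<\lambda.
\end{equation}

The retraction $q:X\to X''_b$ maps $X'_a$ into $X(\{\eta\})=M_\eta\in\cC$. So $q\res X'_a$ has a lift $g:X'_a\to C''_b$. Since $C'_a$ is a summand of $C$, there is a lift $\rho:C\to C''_b$ of $qf$ which equals $gf$ on $C'_a$. Its restriction to $C''_b$ is an automorphism over $X''_b$. After composing $\rho$ and $g$ with the inverse, we may assume that this restriction is the identity. Then $\rho s''_\eta=s''_\eta$ and $\rho s'_\eta=g\mu_\eta\iota_\eta$, whence
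\[u\rho(s''_\eta-s'_\eta)=(h-ug\mu_\eta)\iota_\eta.\]
The map $h-ug\mu_\eta$ is again a lift of $(0,p_j)$. Thus it has the form $(e',\theta)$, where $e':M\to K_j$ and $p_j\theta=p_j$. As $p_j$ is a cover, $\theta$ is an automorphism of $D_j$, and it restricts to an automorphism of $K_j$. We arrive at
\[\xi_j+\theta^{-1}e'\res N=\theta^{-1}u\rho(s''_\eta-s'_\eta).\]
By \eqref{e:guess}, the map $e_j=-\theta^{-1}e'$ satisfies $(\xi_j-e_j)\delta_i\in H^i_j$ for all $i<\lambda$. This contradicts the choice of the colour of $\eta$.
\end{proof}

\begin{thm}\label{t:main}
Assume the weak Vop\v enka principle. Then every covering class of modules, over any ring, is closed under direct limits.
\end{thm}

\begin{proof}
We first prove $(P_\lambda)$ by induction. Passing to a cofinal subchain, we may assume that $\lambda$ is an infinite regular cardinal. Let $(N_i\mid i<\lambda)$ be an increasing chain of summands of $P\in\cC$. Put $Q_i=\bigcup_{l<i}N_l$ for $i\le\lambda$, and $Q=Q_\lambda$. By the induction hypothesis, $Q_i$ is $\cK$-pure in $P$ for $i<\lambda$.

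Apply (W2) to the class of all summands of products of modules from $\cK$. We get a product $K$ of modules from $\cK$ and a map $\beta:Q\to K$ through which every map from $Q$ to a module in $\cK$ factors. It suffices to extend $\beta$ to $P$. Take $Z$, $\pi:M\to Z^\lambda$, $\delta_i$ and $e$ as in Proposition~\ref{p:sum}.

We construct maps $a_i:P\to Z$ vanishing on $Q_i$, for $i<\lambda$, and maps $s_i:Q_i\to M$ extending one another, for $i\le\lambda$, such that
\[es_i=\beta\res Q_i\qquad\text{and}\qquad\pi s_i=a_{<i}\res Q_i.\]
Here $a_{<i}:P\to Z^\lambda$ has coordinates $a_l$ for $l<i$ and zero elsewhere. Start with $s_0=0$, and take unions at limit stages. The second equation survives there because $a_l$ vanishes on $Q_m$ for $m\le l$.

Given $s_i$, extend it by Lemma~\ref{l:lift} to a lift $t:P\to M$ of $a_{<i}$. Extend $\beta\res Q_{i+1}$ to $x:P\to K$. Then $x-et$ vanishes on $Q_i$. Since $e\delta_i$ is a cover, Lemma~\ref{l:lift} gives $a_i:P\to Z$ vanishing on $Q_i$ with $e\delta_ia_i=x-et$. Put $s_{i+1}=(t+\delta_ia_i)\res Q_{i+1}$.

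Finally, let $t:P\to M$ be a lift of $a_{<\lambda}$. Then $s_\lambda-t\res Q$ takes values in $\Ker(\pi)\in\cK$. So it equals $w\beta$ for some $w:K\to\Ker(\pi)$. Applying $e$, we get
\[(1-ew)\beta=et\res Q.\]
By Lemma~\ref{l:basic}(1), $1-ew$ is invertible. Thus $(1-ew)^{-1}et$ extends $\beta$, which proves $(P_\lambda)$.

Now let $(C_i\mid i<\lambda)$ be a well-ordered direct system in $\cC$, and put $P=\bigoplus_{i<\lambda}C_i$. The kernels of the canonical maps $\bigoplus_{l\le i}C_l\to C_i$ form an increasing chain of summands of $P$, whose union is the kernel of $P\to\varinjlim C_i$. By $(P_\lambda)$ and Lemma~\ref{l:lift}, $\varinjlim C_i\in\cC$. Closure under well-ordered direct limits implies closure under all direct limits; see \cite[1.6 and 1.7]{AR2}.
\end{proof}

The two consequences of WVP have separate roles. By (W2), all extension problems for $Q\subseteq P$ reduce to a single one, whose target is a product of kernels of covers. A product of covers need not be a cover, so minimality is available only one factor at a time. The measurable cardinal deals with one factor in Step~4, and Step~5 shows that the errors for all factors lie in common boxes, hence in the radical. No assumption on stationary reflection, or on its failure, is involved.

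Together with the appendix, the theorem gives the following characterization.

\begin{cor}\label{c:equiv}
Let $k$ be any field. The following statements are equivalent:
\begin{enumerate}
\item Enochs' conjecture holds over every ring.
\item Every covering class of modules over the free algebra $k\langle x,y,z\rangle$ is closed under direct limits of countable chains.
\item The weak Vop\v enka principle holds.
\item Ord is Woodin.
\end{enumerate}
\end{cor}

\begin{proof}
The equivalence of (3) and (4) is Wilson's theorem \cite{W2}. The implication $(3)\Longrightarrow(1)$ is Theorem~\ref{t:main}, and $(1)\Longrightarrow(2)$ is trivial.

Suppose that (3) fails. Apply Theorem~\ref{t:converse} to the projective modules over $S=k[t]$. We obtain a covering class $\cC$ over a $k$-algebra $R$ which contains $S$ but not $k[t,t^{-1}]=\varinjlim(S\xrightarrow{t}S\xrightarrow{t}\cdots)$. Lemma~\ref{l:rigid} provides a fully faithful functor $-\otimes_RN$ from $\Mod R$ to $\Mod k\langle x,y,z\rangle$. It preserves direct limits. The essential image of $\cC$ is covering, since the adjoint of a $\cC$-cover of $\Hom(N,X)$ is a cover of $X$. So (2) fails.
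\end{proof}

\begin{rema}
It follows that an inaccessible cardinal $\delta$ is Woodin if and only if $(V_\delta,V_{\delta+1})$ satisfies Enochs' conjecture. Hence, if a Woodin cardinal is consistent, there is no counterexample in ZFC. Relative to this hypothesis, the answer to Zhang's question is independence. On the other hand, if there is an inaccessible limit of supercompact cardinals, the least one is not Mahlo, so it is not Woodin. Thus the conjecture can fail in the presence of a proper class of supercompact cardinals.
\end{rema}

\appendix
\section{Covering classes when the weak Vop\v enka principle fails}

In this appendix, $k$ is a field, $\Lambda=k\langle x,y,z\rangle$, and $(\Gamma_\gamma\mid\gamma\in\Ord)$ is a sequence of graphs witnessing the failure of WVP.

\begin{thm}\label{t:converse}
Let $S$ be a nonzero $k$-algebra and $\mathcal A\subseteq\Mod S$ a precovering class closed under direct summands. There are a surjection of $k$-algebras $R\to S$ and a covering class of $R$-modules whose intersection with $\Mod S$ is $\mathcal A$.
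\end{thm}

We use the graphs to reduce the theorem to a statement about $S$-modules with filtrations indexed by all ordinals. Then we construct a covering class of such filtered modules, reserving two levels of the filtration for each object to be covered.

Let $\mathcal M$ be the category of contravariant functors from countable graphs, the empty one included, to $k$-vector spaces. For a graph $\Gamma$, let $k\Gamma\in\mathcal M$ send $\Sigma$ to the space with basis $\Hom(\Sigma,\Gamma)$. The idea of the next lemma is due to Prze\'zdziecki \cite{Pr}.

\begin{lem}\label{l:linear}
For graphs $\Gamma$ and $\Delta_i$ $(i\in I)$, the maps induced by the homomorphisms $\Gamma\to\Delta_i$ form a basis of $\Hom_{\mathcal M}(k\Gamma,\bigoplus_ik\Delta_i)$.
\end{lem}

\begin{proof}
A natural transformation amounts to a family of finite linear combinations $v_\Sigma$ of elements of $\coprod_i\Hom(\Sigma,\Delta_i)$, compatible with restriction, where $\Sigma$ runs over the countable induced subgraphs of $\Gamma$. The size of the support of $v_\Sigma$ is monotone in $\Sigma$. It is bounded, because any countably many $\Sigma$ have an upper bound. So above some $\Sigma_0$ the restriction maps are bijections between the supports and preserve coefficients. The supports therefore glue to finitely many homomorphisms defined on $\Gamma$. Linear independence holds because finitely many distinct homomorphisms remain distinct on some $\Sigma$.
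\end{proof}

For $k$-algebras $E$ and $E'$, call an $E$-$E'$-bimodule $N$ \emph{rigid} if it is free as a left $E$-module and $-\otimes_EN$ is fully faithful. Tensor products of rigid bimodules are rigid. We need a realization result of a classical kind, cf.\ \cite{Co}.

\begin{lem}\label{l:rigid}
For every $k$-algebra $E$ there are rigid $E$-$\Lambda$-bimodules isomorphic to $E^{(\kappa)}$ as left modules, for arbitrarily large $\kappa$.
\end{lem}

\begin{proof}
Let $G$ be a rigid $k$-$E'$-bimodule with basis $(g_i)_{i\in I}$, and let $(e_i)_{i\in I}$ generate $E$. Adjoin a free generator to $E'$, acting on $E\otimes_kG$ by $e\otimes g_i\mapsto ee_i\otimes g_i$. This makes $E\otimes_kG$ a rigid bimodule. We apply this observation three times.

First take $G=k[t]$, with multiplication by $t$ and the projection onto the constants. It shows that a countably generated $E$ has a rigid $E$-$\Lambda$-bimodule.

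Next take $G$ with basis $(g_A\mid A\subseteq\omega)$, with the operator $g_A\mapsto g_\varnothing$ and, for each $n<\omega$, the projection onto the span of $\{g_A\mid n\in A\}$. It is rigid, since the lines $kg_A$ are the joint eigenspaces of the projections. Combined with the first case, this handles algebras with $2^{\aleph_0}$ generators.

Finally, $\mathcal M$ is a full subcategory of the modules over an algebra of dimension $2^{\aleph_0}$. By Lemma~\ref{l:linear} the modules $G=k\Gamma_\gamma$ are rigid, and their dimensions are unbounded. This handles every $E$.
\end{proof}

Let $\cD$ be the following category. An object is an $S$-module $Y$ with $k$-subspaces $Y^t_\gamma\subseteq Y^2$, for $t\in\{x,y,z\}$ and $\gamma\in\Ord$, which increase with $\gamma$. These chains are constant from some ordinal on; the least such ordinal is the \emph{height} of $Y$. Morphisms are the $S$-linear maps preserving all the subspaces. An object is \emph{discrete} if all its subspaces are zero. Precovers and covers in $\cD$ are defined as for modules.

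\begin{lem}\label{l:transfer}
There is a surjection of $k$-algebras $R\to S$ with the following property. For each covering class $\cC$ in $\cD$, there is a covering class of $R$-modules whose intersection with $\Mod S$ consists of the discrete members of $\cC$.
\end{lem}

\begin{proof}
Consider tuples $X=(X_0,M^x,M^y,M^z)$, where $X_0\in\Mod S$, $M^t\in\mathcal M$ and $M^t(\varnothing)=X_0^2$. They are the unitary modules over an algebra with enough idempotents; let $R$ be its unitalization. The tuples in which all $M^t$ vanish on nonempty graphs are the modules over a quotient of $R$ isomorphic to $S$. Every $R$-module has a largest unitary submodule, so it suffices to construct covers of tuples.

Put $G_\gamma=k\Gamma_\gamma$ and $G_\infty=k\varnothing\subseteq G_\gamma$. Call $X$ \emph{separated} if $\Hom(G_\gamma/G_\infty,M^t)=0$ for all $\gamma$ and $t$. The separated tuples form the torsion-free class of a torsion pair; let $\tau$ be its radical. For separated $X$, evaluation at $\varnothing$ embeds $\Hom(G_\gamma,M^t)$ into $X_0^2$. These subspaces turn $X_0$ into an object $VX$ of $\cD$.

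Conversely, let $Y\in\cD$. For each $t$, choose a basis of $Y^2$ and levels $\ell(v)\in\Ord\cup\{\infty\}$ of its members such that $Y^t_\gamma$ is spanned by those of level at most $\gamma$. Define $UY$ by $X_0=Y$ and $M^t=\bigoplus_vG_{\ell(v)}$. By Lemma~\ref{l:linear}, $UY$ is separated and $VUY=Y$. Moreover, $V$ gives a bijection $\Hom(UY,X)\to\Hom_{\cD}(Y,VX)$ for every separated $X$.

Let $\cC^+$ consist of the tuples $X$ with $X/\tau X\cong UC$ for some $C\in\cC$. Its intersection with $\Mod S$ is as required. Given any $X$, a $\cC$-cover $C\to V(X/\tau X)$ yields a $U(\cC)$-cover $UC\to X/\tau X$. Let $P\to X$ be its pullback. Then $\tau P=\tau X$ and $P/\tau P=UC$. By the pullback property, $P\to X$ is a $\cC^+$-precover. An endomorphism of $P$ over $X$ is the identity on $\tau P$ and induces an automorphism of $UC$, so it is invertible.
\end{proof}

For $Y\in\cD$, let $T(Y)$ be the largest $S$-submodule whose square lies in $Y^t_\gamma$ for all $t$ and all large $\gamma$. Put $F(Y)=Y/T(Y)$. Both constructions are functorial.

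A \emph{layered module} is an $S$-module $A$ with a continuous increasing chain of submodules $(A_\gamma\mid\gamma\in\Ord)$, where $A_0=0$, and a $\Lambda$-module structure on each vector space $A_{\gamma+1}/A_\gamma$, called the $\gamma$th \emph{layer}. The chain need not exhaust $A$, and the actions of $S$ and $\Lambda$ need not commute. We regard $A$ as an object of $\cD$ by putting
\[A^t_\gamma=\{(a,b)\in A_{\gamma+1}^2\mid(a+A_\gamma)t=b+A_\gamma\}.\]
Then $T(A)=\bigcup_\gamma A_\gamma$. The morphisms between layered modules are the $S$-linear maps which preserve the chains and are $\Lambda$-linear on layers.

A \emph{block} $(E,N,Q)$ consists of a $k$-algebra $E$, possibly zero, an $E$-$S$-bimodule $N$ which is also a rigid $E$-$\Lambda$-bimodule, and an $S$-module $Q\supseteq N$. We require that, for every $S$-module $B$,
\[H(B)=\{h\in\Hom_S(N,B)\mid h\text{ extends to }Q\}\]
be an injective $E$-submodule of $\Hom_S(N,B)$. For an $E$-module $W$, call an $S$-linear map $h:W\otimes_EN\to B$ \emph{admissible} if $h(w\otimes-)\in H(B)$ for all $w\in W$. The admissible maps form the group $\Hom_E(W,H(B))$.

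Call an embedding $W\otimes_EN\subseteq A$ \emph{tight} if, for all $B$, the maps $W\otimes_EN\to B$ which extend to $A$ are exactly the admissible ones. The pushout $Q(W)$ of $W\otimes_EN\leftarrow N^{(W)}\to Q^{(W)}$ gives a tight embedding.

Suppose that blocks $(E_\gamma,N_\gamma,Q_\gamma)$, with associated functors $H_\gamma$, are given for $\gamma<\delta$. Let $\cL_\delta$ be the class of layered modules $A$ such that $T(A)=A_\delta$ and:
\begin{enumerate}
\item[(L1)] for $\gamma<\delta$, the $\gamma$th layer has the form $W\otimes_{E_\gamma}N_\gamma$, compatibly with both actions, and its embedding into $A/A_\gamma$ is tight;
\item[(L2)] for each limit ordinal $\beta$, an $S$-linear map $A_\beta\to B$ extends to $A$ whenever its restrictions to all $A_\gamma$, $\gamma<\beta$, do.
\end{enumerate}

\begin{lem}\label{l:precover}
Every $Y\in\cD$ has a surjective $\cL_\delta$-precover.
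\end{lem}

\begin{proof}
For $\gamma\le\delta$ we construct layered modules
\[A^\gamma=Y\oplus\bigoplus_{\beta<\gamma}Q_\beta(W_\beta)\]
with chains $(A_\beta\mid\beta\le\gamma)$, constant afterwards, such that the projection $f$ onto $Y$ is a morphism. Start with the discrete module $Y$, and take unions at limit stages.

Given $A^\gamma$, make $\bar A=A^\gamma/A_\gamma$ an object of $\cD$ by letting $\bar A^t_\beta$ be the image of $(f\times f)^{-1}(Y^t_\beta)$. Regard $N_\gamma$ as a layered module concentrated in the $\gamma$th layer. Let $W_\gamma$ be the $E_\gamma$-module of those $w\in H_\gamma(\bar A)$ which are morphisms in $\cD$. The evaluation map $\ev:W_\gamma\otimes N_\gamma\to\bar A$ is admissible. Put
\[A_{\gamma+1}=\{(a,q)\in A^\gamma\oplus(W_\gamma\otimes N_\gamma)\mid a+A_\gamma=\ev(q)\}.\]
The new layer is $W_\gamma\otimes N_\gamma$, and it is tight in $\bar A\oplus Q_\gamma(W_\gamma)$. The projection $f$ is still a morphism, because $\ev$ is one and $f(A_\gamma)^2\subseteq Y^t_\gamma$.

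The module $A=A^\delta$ satisfies (L1), since each $A^{\gamma+1}$ is a summand of it. For (L2), let $h:A_\beta\to B$ be as in that condition. We recursively find compatible maps $h^\gamma:A^\gamma\to B$ extending $h\res A_\gamma$, for $\gamma\le\beta$. Given $h^\gamma$, extend it by zero. Its difference with $h$ induces an admissible map on the $\gamma$th layer. An extension of this map to $Q_\gamma(W_\gamma)$ supplies the remaining component of $h^{\gamma+1}$.

Now let $g:C\to Y$ be a morphism with $C\in\cL_\delta$. We construct compatible maps $C_\gamma\to A_\gamma$ over $Y$ which respect the layers below $\gamma$ and extend to $S$-linear maps $C\to A$. At limit stages we use (L2) for $C$.

At stage $\gamma$, take such an extension, project it to $A^\gamma$, and replace its first coordinate by $g$. This gives an extension $u:C\to A^\gamma$ with $fu=g$. Let $W\otimes N_\gamma$ be the $\gamma$th layer of $C$, and $\bar u:C/C_\gamma\to\bar A$ the induced map. By tightness, and since $g$ is a morphism, $\varphi(w)=\bar u(w\otimes-)$ defines an $E_\gamma$-linear map $W\to W_\gamma$. The map $\varphi\otimes N_\gamma$ is admissible as a map into $Q_\gamma(W_\gamma)$. So it extends to $v:C/C_\gamma\to Q_\gamma(W_\gamma)$, and $(u,v)$ restricts to the required map on $C_{\gamma+1}$. At stage $\delta$, the extension $u$ is a morphism with $fu=g$.
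\end{proof}

\begin{lem}\label{l:block}
For any $S$-modules $N^\circ\subseteq Q^\circ$, there are a block $(E,N,Q)$ and maps $\pi:Q\to Q^\circ$ and $\iota:Q^\circ\to Q$ such that:
\begin{enumerate}
\item $\pi$ and $\iota$ induce mutually inverse maps between $Q/N$ and $Q^\circ/N^\circ$;
\item each $w\in H(Q^\circ)$ with $w(N)\subseteq N^\circ$ is uniquely of the form $\pi e+h$, where $e\in E$ and $h\in H(N^\circ)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Phi$ be the free $k$-algebra on the set of endomorphisms of $Q^\circ$ preserving $N^\circ$. Submodules of free left or right $\Phi$-modules are free \cite{Cohn}. In particular, quotients of injective $\Phi$-modules are injective. The algebra $\Phi$ acts on the left on $Q^\circ$ and on $F=Q^\circ/N^\circ$. Let $\mathfrak a$ be the ideal of those elements whose action on $F$ factors through $Q^\circ\to F$, and put $E=\Phi/\mathfrak a$.

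Let $Q'=\Phi\otimes_kQ^\circ$, let $\pi':Q'\to Q^\circ$ be the action, and put $N'=\pi'^{-1}(N^\circ)$. The $\Phi$-module $\Hom_S(Q',B)\cong\Hom_k(\Phi,\Hom_S(Q^\circ,B))$ is injective. Hence so is its image $H'(B)$ in $\Hom_S(N',B)$.

For $a\in\mathfrak a$, the action of $a$ on $F=Q'/N'$ factors through $Q'$. So its action on $N'$ extends to a map $Q'\to N'$. It follows that $\mathfrak a$ annihilates $\Hom_S(N',B)/H'(B)$, and thus any complement of $H'(B)$. Applying this to $\pi'\res N':N'\to N^\circ$, we find $r:Q'\to N^\circ$ such that $\pi'-r$ vanishes on $\mathfrak aN'$. Put
\[N=N'/\mathfrak aN'\oplus(E\otimes_kS)^{(\kappa)}\ \subseteq\ Q=Q'/\mathfrak aN'\oplus(E\otimes_kS)^{(\kappa)}.\]
For large $\kappa$ we have $N\cong E^{(\kappa)}$ as a left module. So Lemma~\ref{l:rigid} gives $N$ a rigid structure for a suitable $\kappa$. The $E$-module $H(B)$ is the product of the annihilator of $\mathfrak a$ in $H'(B)$ with $\Hom_k(E,B)^\kappa$, so it is injective. Let $\pi$ be induced by $\pi'-r$ on the first summand and zero on the second, and let $\iota(q)=1\otimes q$. Then (1) holds.

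For (2), extend $w$ to $Q$. Then $a=w\iota$ is one of the generators of $\Phi$. The maps $w$ and $\pi a$ induce the same map on $F$, so $w-\pi a$ maps $Q$ into $N^\circ$. This proves existence. If $a\in\Phi$ and $\pi a\res N$ extends to $h:Q\to N^\circ$, then $\pi a-h$ induces a map $F\to Q^\circ$ showing that $a\in\mathfrak a$. This proves uniqueness.
\end{proof}

\begin{lem}\label{l:choice}
Blocks can be chosen for all ordinals so that, with $\cL=\bigcup_\delta\cL_\delta$, every $Y\in\cD$ has an $\cL$-precover $C\to Y$ inducing an isomorphism $F(C)\to F(Y)$.
\end{lem}

\begin{proof}
Enumerate the objects of $\cD$ by ordinals and treat them in turn. When $Y$ is reached, insert zero blocks if necessary, so that blocks are defined exactly below an ordinal $\gamma$ which is at least the height of $Y$. Let $A\to Y$ be a surjective $\cL_\gamma$-precover. Put $Q^\circ=A/A_\gamma$ and let $N^\circ$ be the kernel of $Q^\circ\to F(Y)$.

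As the $\gamma$th block take $(k,G,G)$, where $G=N^\circ\oplus S^{(\kappa)}$ carries a rigid $k$-$\Lambda$-structure for a suitable $\kappa$. For this block, tight means split. As the next block take $(E,N,Q)$ from Lemma~\ref{l:block}.

Put $V=\Hom_S(G,N^\circ)$. The map $\ev:V\otimes_kG\to N^\circ$ has a section $s$. Hence
\[p=(\ev,\pi):P=(V\otimes_kG)\oplus Q\to Q^\circ\]
has the section $s'=\iota+s(1-\pi\iota)$. Let $C=A\times_{Q^\circ}P$, with $C_\beta=A_\beta\times0$ for $\beta\le\gamma$. Let $C_{\gamma+1}$ and $C_{\gamma+2}=T(C)$ be the preimages of $V\otimes G$ and of $p^{-1}(N^\circ)=(V\otimes G)\oplus N$. Since $p$ splits, $C\in\cL_{\gamma+2}$. The map $C\to Y$ sends $T(C)$ into $T(Y)$, so it is a morphism, and it induces $F(C)\cong F(Y)$.

Whatever the later blocks are, let $D\in\cL$ and let $D\to Y$ be a morphism. Forgetting the layers of $D$ from $\gamma$ on, we can factor it through a map $u:D\to A$. The induced map $\bar u:D/D_\gamma\to Q^\circ$ sends $T(D)/D_\gamma$ into $N^\circ$. It suffices to find $v:D/D_\gamma\to P$ with $pv=\bar u$ which respects the layers $\gamma$ and $\gamma+1$. Indeed, $(u,v):D\to C$ then sends $T(D)$ into $C_{\gamma+2}$, so it is a morphism.

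By (L1), $D/D_\gamma=(V'\otimes_kG)\oplus D'$, where the first summand is the $\gamma$th layer and the next layer $W\otimes_EN$ is tight in $D'$. On the first summand, let $v$ be induced by the map $V'\to V$ adjoint to $\bar u$.

By Lemma~\ref{l:block}(2), the restriction of $\bar u$ to $W\otimes N$ equals $\pi(\varphi\otimes N)+h$, where $\varphi:W\to E$ is $E$-linear and $h:W\otimes N\to N^\circ$ is admissible. By tightness, $\varphi\otimes N$ extends to $v_1:D'\to Q$ and $h$ extends to $v_2:D'\to N^\circ$. On $D'$ put
\[v=v_1+sv_2+s'(\bar u-\pi v_1-v_2).\]
Then $pv=\bar u$, and $v$ restricts to $\varphi\otimes N+sh$ on $W\otimes N$, as required.
\end{proof}

Fix such a choice of blocks. Direct limits of layered modules in $\cD$ are again layered, and are computed termwise.

\begin{lem}\label{l:limit}
Let $A$ be the limit of a direct system $(A^i)$ in $\cL$ whose transition maps induce isomorphisms between the modules $F(A^i)$.
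\begin{enumerate}
\item Let $p:B\to B''$, $g:A\to B''$ and $h:A_\beta\to B$ be $S$-linear. Consider the problem of finding an $S$-linear map $u:A\to B$ which extends $h$ and satisfies $pu=g$. If the induced problem on each $A^i$ has a solution, then so does the problem on $A$.
\item $A\in\cL$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $B'=\Ker(p)$. We extend $h$ recursively to maps $h_\gamma:A_\gamma\to B$, $\gamma\ge\beta$, keeping the problem solvable on every $A^i$. At a limit stage take the union. Solvability on $A^i$ follows by subtracting a solution of the original problem and applying (L2) to the resulting map $A^i_\gamma\to B'$.

Given $h_\gamma$, choose solutions $u_i:A^i\to B$. By rigidity, the $\gamma$th layers are $W^i\otimes N_\gamma$ for a direct system $(W^i)$. For $i\le j$, the difference of $u_j$ and $u_i$ on $A^i$ induces an admissible map on this layer. These maps form a $1$-cocycle of the inverse system $\Hom_{E_\gamma}(W^i,H_\gamma(B'))$. Since $H_\gamma(B')$ is injective and direct limits are exact, $\varprojlim^1$ of this system vanishes. By tightness we can therefore correct each $u_i$ by a map $A^i/A^i_\gamma\to B'$ so that the restrictions to the $A^i_{\gamma+1}$ become compatible. They define $h_{\gamma+1}$.

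For large $\gamma$, the map $h_\gamma$ is defined on $T(A)$. Since $F(A^i)\cong F(A)$, the module $A$ is the pushout of $A^i\leftarrow T(A^i)\to T(A)$. So $h_\gamma$ and a solution on one $A^i$ glue to a solution on $A$.

(2) The $\gamma$th layer of $A$ is $(\varinjlim W^i)\otimes N_\gamma$. Its embedding into $A/A_\gamma$ is admissible, so every map which extends is admissible. The converse, and also (L2), follow from (1) with $B''=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:converse}]
Let $\cC$ consist of those $C\in\cL$ for which the $S$-linear map $C\to F(C)$ factors through a module from $\mathcal A$. Its discrete members are exactly the modules in $\mathcal A$. By Lemma~\ref{l:transfer}, it remains to show that $\cC$ is covering in $\cD$.

Let $Y\in\cD$, and let $B\to F(Y)$ be an $\mathcal A$-precover. Equip $Y'=Y\times_{F(Y)}B$ with the preimages of the subspaces $Y^t_\gamma$. Then $F(Y')$ is the image of $B$ in $F(Y)$, and every morphism from a member of $\cC$ to $Y$ factors through $Y'$. So Lemma~\ref{l:choice}, applied to $Y'$, gives a $\cC$-precover $C\to Y$ for which $F(C)\to F(Y)$ is injective.

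Let $\mathcal P$ be the category of all such precovers and morphisms over $Y$. There is a morphism from any object of $\mathcal P$ to any other, so all morphisms induce isomorphisms under $F$. By Lemma~\ref{l:limit}, $\mathcal P$ is closed under direct limits. Here the factorization through $\mathcal A$ comes from part (1), with $\beta=0$ and with $p$ an $\mathcal A$-precover.

We finish with Enochs' argument \cite{En}, applied to the functor $\gr C=\bigoplus_\gamma C_{\gamma+1}/C_\gamma$, which preserves direct limits. Each $C\in\mathcal P$ has a morphism $c:C\to C'$ in $\mathcal P$ such that $\Ker(\gr c)$ cannot be enlarged by composing $c$ with another morphism. Otherwise, taking direct limits at limit stages, we would get arbitrarily long strictly increasing chains of subspaces of $\gr C$. Iterate this choice $\omega$ times and pass to the limit. We obtain $C\in\mathcal P$ such that $\gr c$ is injective for every morphism $c:C\to C'$ in $\mathcal P$.

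Let $c$ be an endomorphism of this $C$ over $Y$. Form a well-ordered system of copies of $C$, using $c$ at successor stages and mapping the direct limit back to $C$ at limit stages. All its maps are injective under $\gr$. If $\gr c$ were not surjective, we would again get arbitrarily long strictly increasing chains of subspaces of $\gr C$. Thus $\gr c$ and $F(c)$ are both bijective, so $c$ is an automorphism. Hence $C\to Y$ is a cover.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR1} J. Ad\'amek, J. Rosick\'y, \emph{On injectivity in locally presentable categories}, Trans. Amer. Math. Soc. \textbf{336} (1993), 785--804.

\bibitem{AR2} J. Ad\'amek, J. Rosick\'y, \emph{Locally Presentable and Accessible Categories}, Cambridge Univ. Press, 1994.

\bibitem{ART} J. Ad\'amek, J. Rosick\'y, V. Trnkov\'a, \emph{Are all limit-closed subcategories of locally presentable categories reflective?}, Lecture Notes in Math. \textbf{1348}, Springer, 1988, 1--18.

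\bibitem{AST} L. Angeleri H\"ugel, J. \v Saroch, J. Trlifaj, \emph{Approximations and Mittag-Leffler conditions---the applications}, Israel J. Math. \textbf{226} (2018), 757--780.

\bibitem{Ba} H. Bass, \emph{Finitistic dimension and a homological generalization of semi-primary rings}, Trans. Amer. Math. Soc. \textbf{95} (1960), 466--488.

\bibitem{BPS} S. Bazzoni, L. Positselski, J. \v S\v tov\'\i\v cek, \emph{Projective covers of flat contramodules}, arXiv:1911.11720.

\bibitem{BS} S. Bazzoni, J. \v Saroch, \emph{Enochs Conjecture for cotorsion pairs and more}, arXiv:2303.08471.

\bibitem{BEE} L. Bican, R. El Bashir, E. Enochs, \emph{All modules have flat covers}, Bull. London Math. Soc. \textbf{33} (2001), 385--390.

\bibitem{Cohn} P. M. Cohn, \emph{Free Ideal Rings and Localization in General Rings}, Cambridge Univ. Press, 2006.

\bibitem{Co} A. L. S. Corner, \emph{Endomorphism algebras of large modules with distinguished submodules}, J. Algebra \textbf{11} (1969), 155--185.

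\bibitem{ES} P. C. Eklof, S. Shelah, \emph{On the existence of precovers}, Illinois J. Math. \textbf{47} (2003), 173--188.

\bibitem{En} E. Enochs, \emph{Injective and flat covers, envelopes and resolvents}, Israel J. Math. \textbf{39} (1981), 189--209.

\bibitem{JL} C. U. Jensen, H. Lenzing, \emph{Model Theoretic Algebra}, Gordon and Breach, 1989.

\bibitem{Pr} A. J. Prze\'zdziecki, \emph{An almost full embedding of the category of graphs into the category of abelian groups}, Adv. Math. \textbf{257} (2014), 527--545.

\bibitem{Sa} J. \v Saroch, \emph{Enochs' conjecture for small precovering classes of modules}, arXiv preprint, 2021.

\bibitem{Sh} S. Shelah, \emph{$\aleph_n$-free abelian group with no non-zero homomorphisms to $\mathbb Z$}, Cubo \textbf{9} (2007), 59--79.

\bibitem{Wh} R. Whitley, \emph{Projecting $m$ onto $c_0$}, Amer. Math. Monthly \textbf{73} (1966), 285--286.

\bibitem{W1} T. M. Wilson, \emph{Weak Vop\v enka's Principle does not imply Vop\v enka's Principle}, Adv. Math. \textbf{363} (2020); arXiv:1909.09333.

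\bibitem{W2} T. M. Wilson, \emph{The large cardinal strength of Weak Vop\v enka's Principle}, J. Math. Log. \textbf{22} (2022); arXiv:1907.00284.

\bibitem{Zh} C. Zhang, \emph{A counterexample to Enochs' conjecture under $V=L$}, arXiv:2609.25495.

\end{thebibliography}

\end{document}
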